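\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{df}{Definition}[section]
\newtheorem{lm}[df]{Lemma}
\newtheorem{prop}[df]{Proposition}
\newtheorem{thm}[df]{Theorem}
\newtheorem{cor}[df]{Corollary}
\numberwithin{equation}{section}

\newcommand{\qed}{$\Box$}
\newcommand{\E}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\bp}{\mathbf p}
\newcommand{\bfe}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\fh}{\mathfrak h}
\newcommand{\sk}{\mathsf k}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\les}{\lesssim}

\begin{document}

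\title{Finite thermal conductivity of a stochastic anharmonic crystal far from equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider an unpinned anharmonic crystal of length $N$ between two Langevin heat baths at arbitrary distinct temperatures. The Hamiltonian dynamics is perturbed by a noise of any positive intensity, with a fixed and sufficiently large range, that conserves both energy and momentum. We prove that in dimension $d\ge3$ the long time heat current is exactly of order $1/N$, as Fourier's law predicts. The potential has bounded curvature, but need not be convex, even, or close to quadratic. In dimensions two and one we bound the conductivity by $N^{\eta}$ and $N^{1/2+\eta}$, respectively, for small $\eta>0$. The proof estimates the flux of Shannon entropy through a plane by the square root of the local entropy production.
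\end{abstract}

\section{Introduction}

An insulating crystal of length $N$, with its ends held at temperatures $T_L>T_R$, carries a steady heat current $J_N$ per unit area. According to Fourier's law, the conductivity
\begin{equation}\label{kap}
\kappa_N=\frac{NJ_N}{T_L-T_R}
\end{equation}
has a finite and positive limit as $N\to\infty$. Deriving even this order of magnitude from a microscopic dynamics is a basic problem of statistical mechanics, see \cite{BLR}. The standard model is a lattice of oscillators with the Hamiltonian
\begin{equation}\label{H}
H=\sum_i\frac{p_i^2}{2}+\sum_{i}\sum_{a=1}^dV(q_{i+\bfe_a}-q_i).
\end{equation}
It conserves momentum, so long sound waves are only weakly damped. One expects $\kappa_N$ to diverge for $d=1,2$ and to stay bounded for $d\ge3$. The three dimensional case is delicate even numerically: compare \cite{SI} with \cite{SD}.

Basile, Bernardin and Olla \cite{BBO1,BBO2} proposed to add a local random exchange of momenta that keeps both conservation laws. When $V$ is quadratic this gives the stochastic lattice wave equation, which is well understood. For a weak noise, the mean energy of the chain obeys a linear Boltzmann equation \cite{BOS}. Komorowski, Olla and Ryzhik \cite{KOR} showed that each compensated Fourier mode becomes an Ornstein-Uhlenbeck process, with a damping rate of order $|k|^2$ at small wave numbers $k$. The conductivity should thus behave like $\int|k|^{-2}dk$, which converges at the origin precisely when $d\ge3$. In one dimension the energy follows a fractional heat equation, both in the infinite chain \cite{JKO} and between heat baths \cite{KO}. All these results use the linearity of the dynamics.

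For a uniformly convex $V$ with bounded $V''$, it is shown in \cite[Theorem 3]{BBO2} that a finite size Green-Kubo integral, computed in equilibrium, is at most of order $1$, $(\log N)^2$ and $\sqrt N$ for $d\ge3$, $d=2$ and $d=1$, respectively. It is conjectured there that the conductivity \eqref{kap} of the open system behaves like this integral. Open systems have been studied through their entropy production when the noise destroys momentum, see \cite{BO1,BLLO,BO2}. Such a noise damps all sound waves. If momentum is conserved, a long wave can carry a large energy current while producing almost no entropy, and the entropy production does not control the energy current locally. To our knowledge, no bound of order $1/N$ has been obtained for the steady current of a nonlinear, momentum conserving crystal.

In this article we prove such a bound, at any temperature difference. Theorem \ref{main} states that for $d\ge3$ and all large $N$
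\begin{equation}\label{intro-main}
\frac1{C_*}\,\frac{T_R}{T_L}\le\kappa_N\le C_*\,\frac{T_L}{T_R},
\end{equation}
with $C_*$ independent of $N$ and of the temperatures. We use no information about the Gibbs measures, so phase transitions are allowed. Neither the anharmonicity nor the inverse intensity of the noise has to be small.

The idea is to follow entropy instead of energy. The hot bath supplies entropy at the rate $J_N/T_L$ per unit area, and at least this much has to cross every plane. The entropy production per unit volume is
\[
\si=\frac{J_N}{N}\Big(\frac1{T_R}-\frac1{T_L}\Big).
\]
We show that the flux of Shannon entropy through a typical plane is $O(\sqrt\si)$, which gives the upper bound in \eqref{intro-main}. The energy flux contains the force acting across the plane. The entropy flux contains only the part of this force that \emph{cannot be predicted} from the configuration on the hot side. These unpredictable parts are martingale differences in the position of the plane, whatever the state of the system. We show that their averages over cubes of side $r$ are essentially of size $r^{-d/2}$. Exchanging momenta at distance $r$ changes the law by $O(r\sqrt\si)$. The flux is then bounded by $\sqrt\si\sum_rr^{1-d/2}$, with $r$ dyadic, and the sum converges for $d\ge3$.

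Several tools come from earlier work. The global entropy balance is classical, see \cite{EPR,BO1}. Entropies of marginals were used to characterize stationary states in \cite{Hol,FFL}. The estimate of long exchanges by short ones is that of the two-block argument \cite{GPV}, and multiscale estimates that converge in $d\ge3$ appear in \cite{EMY}. Our moment bounds are in the spirit of Stein's method, see \cite{Cha}.

Let us also say what is not proved. We determine the order of $\kappa_N$, but not the existence of its limit. The noise is built from the three-body rotations of \cite{BBO2,KOR}, with constant rates. However, its range has to exceed a constant that depends only on $d$, so the nearest neighbor noise of those papers is not covered. Finally, $V''$ has to be bounded, so a Fermi-Pasta-Ulam potential must be modified near infinity.

Section \ref{prelim} describes the model, and the results are stated in Section \ref{results}. In Section \ref{proof} we reduce them to two propositions, which are proved in Sections \ref{flux} and \ref{multi}. Appendix \ref{appA} deals with the regularity of the law and the existence of stationary states.

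\section{Preliminaries}\label{prelim}

\subsection{The crystal in contact with heat baths}

Fix integers $\ell\ge2$ and $N,M\ge3$. The atoms are labeled by the \emph{sites}
\[
i\in\{1,\dots,\ell N\}\times(\bbZ/\ell M\bbZ)^{d-1}.
\]
A configuration $\om=(q,p)$ consists of real displacements $q_i$ and momenta $p_i$. The Hamiltonian is \eqref{H}, with fixed ends: $q_i=0$ if $i_1=0$ or $i_1=\ell N+1$. The force is $F_i=-\partial H/\partial q_i$. We assume throughout that
\begin{itemize}
\item[(V)] $V$ is smooth and non-negative, and each of its derivatives of order at least two is bounded.
\end{itemize}

We divide the lattice into cubes of side $\ell$, called \emph{cells}. Each contains $m=\ell^d$ sites. The cells are labeled by $x\in\{1,\dots,N\}\times(\bbZ/M\bbZ)^{d-1}$, and those with $x_1=n$ form \emph{layer} $n$. An \emph{edge} $e=\{x,y\}$ is a pair of adjacent cells. The vector fields
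\[
Y_{ijl}=(p_j-p_l)\partial_{p_i}+(p_l-p_i)\partial_{p_j}+(p_i-p_j)\partial_{p_l}
\]
preserve the momentum and the kinetic energy of the three atoms involved. We let
\[
\Delta_e=\frac1{2m}\sum_{\{i,j,l\}\subset x\cup y}Y_{ijl}^2,\qquad
\cS=\sum_e\Delta_e,\qquad
\cA=\sum_i(p_i\partial_{q_i}+F_i\partial_{p_i}).
\]
The dynamics is the diffusion with the generator
\begin{equation}\label{gen}
L=\cA+\epsilon\cS
+\gamma\sum_{i\in\text{layer }1}(T_L\partial_{p_i}^2-p_i\partial_{p_i})
+\gamma\sum_{i\in\text{layer }N}(T_R\partial_{p_i}^2-p_i\partial_{p_i}),
\end{equation}
where $\epsilon,\gamma>0$ and $T_L>T_R>0$.

\subsection{Geometry of the noise}

Denote by $\bp_x\in\bbR^m$ and $\bp_e\in\bbR^{2m}$ the momenta in a cell and in an edge, and let $\one=(1,\dots,1)$. A tilde over a vector means that the mean of its coordinates has been subtracted. Let $u_x$ be the mean momentum in $x$, and
\[
s_x=|\tilde\bp_x|,\qquad R_e^2=|\tilde\bp_e|^2=s_x^2+s_y^2+\frac m2(u_x-u_y)^2 .
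\]
Let $\Pi_e$ be the orthogonal projection of $\bbR^{2m}$ onto $\{\one,\bp_e\}^\perp$. Up to sign, the numbers $Y_{ijl}f$ are the $3\times3$ minors of the matrix $(\one,\bp_e,\nabla_{\bp_e}f)$. The Cauchy-Binet formula gives
\begin{equation}\label{gamma}
\Gamma_e(f):=\frac1{2m}\sum(Y_{ijl}f)^2=R_e^2|\Pi_e\nabla_{\bp_e}f|^2 .
\end{equation}
We write $\Gamma_e(f,g)$ for the associated bilinear form. Fixing the momentum and the kinetic energy of $e$ defines a sphere of dimension $2m-2$, which we call a \emph{sphere of $e$}. By \eqref{gamma}, $\Delta_e$ is its Laplace-Beltrami operator, with the radius rescaled to one:
\begin{equation}\label{lap}
\Delta_ef=R_e^2\,{\rm Tr}(\Pi_e\nabla^2_{\bp_e}f)-(2m-2)\,\tilde\bp_e\cdot\nabla_{\bp_e}f .
\end{equation}
In particular, for $x\in e$,
\begin{equation}\label{logs}
\Delta_e\log s_x=(m-3)\frac{R_e^2}{s_x^2}-(2m-3),\qquad
\Gamma_e(\log s_x)=\frac{R_e^2}{s_x^2}-1 .
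\end{equation}

\subsection{The heat current}

We call a probability density $\nu$ \emph{regular} if it is a Schwartz function and $\int|\nabla\log\nu|^a\nu<\infty$ for all $a\ge1$. Examples are Gaussian densities and the usual bump functions. Denote by $\nu_t$ the density of the process at time $t$.

\begin{prop}\label{reg}
(i) If $\nu_0$ is regular then so is $\nu_t$, with bounds that are locally uniform in $t$.

(ii) If $\inf V''>0$ then an invariant probability measure exists. Every such measure has a smooth density and finite mean energy.
\end{prop}

The proof is in Appendix \ref{appA}. Given a regular $\nu_0$, the mean heat current out of the hot bath up to time $\tau$, per unit area, is
\[
J(\tau)=\frac{\gamma}{\tau M^{d-1}}\int_0^\tau\!\!\int\sum_{i\in\text{layer }1}(T_L-p_i^2)\,\nu_t\,d\om\,dt .
\]
Let $J^-$ and $J^+$ be its lower and upper limits as $\tau\to\infty$, and set
\[
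\kappa_N^\pm=\frac{NJ^\pm}{T_L-T_R}.
\]
These quantities are defined even if there is no stationary state.

\section{Bounds on the conductivity}\label{results}

\subsection{Dimension three and higher}

For $1\le n\le N$, let $\mu_n^\tau$ be the law of $\bp_x$, averaged over the times in $[0,\tau]$ and the cells $x$ of layer $n$. Let $\mu_0^\tau$ and $\mu_{N+1}^\tau$ be the centered Maxwellians on $\bbR^m$ at temperatures $T_L$ and $T_R$. Our main result is the following.

\begin{thm}\label{main}
Let $d\ge3$. There is $\ell_0$, depending only on $d$, with the following property. For $\ell\ge\ell_0$, $\epsilon,\gamma>0$ and $V$ satisfying (V), there is a constant $C_*$ such that, for all $T_L>T_R>0$, all $N\ge N_0$, all $M\ge\sqrt N$ and every regular $\nu_0$:

(i) the conductivity satisfies
\begin{equation}\label{mainineq}
\frac1{C_*}\,\frac{T_R}{T_L}\le\kappa_N^-\le\kappa_N^+\le C_*\,\frac{T_L}{T_R};
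\end{equation}

(ii) for $0\le n,n'\le N+1$,
\[
\limsup_{\tau\to\infty}\|\mu^\tau_n-\mu^\tau_{n'}\|_{\rm TV}\le C_*\,\frac{T_L-T_R}{T_R}\sqrt{\frac{|n-n'|}{N}} .
\]
The constant $C_*$ depends only on $d,\ell,\epsilon,\gamma$ and $\|V''\|_\infty$. The threshold $N_0$ depends on these parameters and on $T_L/T_R$.
\end{thm}

{\bf Remark.} Part (ii) says that the local law of the momenta changes continuously on the macroscopic scale. In particular, it has no jump at the baths.

\begin{cor}\label{cor}
Suppose in addition that $\inf V''>0$. Then stationary states exist, and the conductivity \eqref{kap} of each of them satisfies \eqref{intro-main}.
\end{cor}
{\bf Proof.} By Proposition \ref{reg}, an ergodic invariant measure has a smooth density. It therefore dominates a multiple of a regular density $\nu_0$. By the $L^1$ ergodic theorem, the corresponding $J(\tau)$ converges to the stationary current. The general case follows from the ergodic decomposition. \qed

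\subsection{Dimensions one and two}

In low dimensions the same argument recovers the Green-Kubo bounds of \cite{BBO2} for the open system, up to an arbitrarily small power of $N$.

\begin{thm}\label{low}
For each $\eta>0$ there is $\ell_0(\eta)$ such that the following holds for $\ell\ge\ell_0(\eta)$, $\epsilon,\gamma>0$, $T_L>T_R>0$ and $V$ satisfying (V). For all large $N$ and every regular $\nu_0$,
\[
\kappa_N^+\le N^{\eta}\quad\text{if $d=2$ and $M\ge N$},\qquad\quad
\kappa_N^+\le N^{1/2+\eta}\quad\text{if $d=1$}.
\]
\end{thm}

\section{Proofs of Theorems \ref{main} and \ref{low}}\label{proof}

We first show that the entropy production makes the law almost invariant under local rearrangements of the momenta. This gives the lower bound. We then choose a slab in which the production is not above average, and prove moment bounds there. Since no a priori bound on the local temperature is available, these concern only quantities that are invariant under a change of the energy scale. The upper bound then follows from Propositions \ref{P1} and \ref{P2}.

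Multiplying $t$ and $q$ by $\epsilon$ replaces $(\epsilon,\gamma,V)$ by $(1,\gamma/\epsilon,V(\cdot/\epsilon))$, so we assume that $\epsilon=1$. Averaging $\nu_0$ over the transversal translations of the cells changes neither $J(\tau)$ nor $\mu_n^\tau$, so we assume that $\nu_t$ is invariant under them. From now on the time is a random variable, uniform on $[0,\tau]$:
\[
\E f=\frac1\tau\int_0^\tau\!\!\int f(t,\om)\nu_t(\om)\,d\om\,dt,\qquad\|f\|_a=(\E|f|^a)^{1/a}.
\]
We write $\nu$ for $\nu_t(\om)$. The constants in $\les$ and $O(\cdot)$ depend only on $d,\ell,\gamma$ and $\|V''\|_\infty$. The symbol $o(1)$ refers to $\tau\to\infty$ with everything else fixed, and $\tau$ is always taken large. By Dynkin's formula, $\E Lf=o(1)$ if $f$ is bounded, and $\E Lf\ge-o(1)$ if $f\ge0$. The integrations by parts below are justified in Appendix \ref{appA}.

\subsection{Entropy production and the lower bound}

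Let $I_e=\E\,\Gamma_e(\log\nu)$, and let $I(n)$ be the maximum of $I_e$ over the edges that meet layer $n$. For a cell $x$ of the first layer, put
\[
I_L=\gamma T_L\sum_{i\in x}\E(\partial_{p_i}\log\nu+p_i/T_L)^2 .
\]
Define $I_R$ in the same way, and let $J_R(\tau)$ be the mean current into the cold bath. Differentiating $\Ent(\nu_t)=-\int\nu_t\log\nu_t$ gives
\[
\frac{\Ent(\nu_\tau)-\Ent(\nu_0)}{\tau}=\sum_eI_e+M^{d-1}\Big(I_L+I_R+\frac{J(\tau)}{T_L}-\frac{J_R(\tau)}{T_R}\Big).
\]
Since $H\ge0$, the energy balance yields $J_R(\tau)\le J(\tau)+o(1)$. The mean energy grows at most linearly, so the second moments of $(q,p)$ grow at most polynomially. Hence $\Ent(\nu_\tau)$ is bounded above by a multiple of $\log\tau$, and
\begin{equation}\label{prod}
I_L+I_R+\sum_nI(n)\les\Big(\frac1{T_R}-\frac1{T_L}\Big)J(\tau)+o(1).
\end{equation}

For an orthogonal involution $\vartheta$ of the momenta, let
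\[
\fh(\vartheta)^2=\frac1\tau\int_0^\tau\!\!\int\big(\sqrt{\nu_t\circ\vartheta}-\sqrt{\nu_t}\big)^2d\om\,dt .
\]
We say that $f$ is \emph{odd} under $\vartheta$ if $f\circ\vartheta=-f$. The Cauchy-Schwarz and triangle inequalities give
\begin{align}
|\E f|&\le\fh(\vartheta)\|f\|_2&&\text{if $f$ is odd},\label{odd}\\
\E f&\le2\,\E[f\circ\vartheta]+2\,\fh(\vartheta)^2&&\text{if }0\le f\le1.\label{move}
\end{align}
If $\vartheta$ acts only on $\bp_e$ and preserves the spheres of $e$, the Poincar\'e inequality on the sphere shows that
\begin{equation}\label{hloc}
\fh(\vartheta)\les\sqrt{I_e}.
\end{equation}
This applies to the exchange of two momenta in $e$, to the exchange of $\bp_x$ and $\bp_y$, and to the reflection $\tilde\bp_x\mapsto-\tilde\bp_x$. The exchange $\vartheta_{xy}$ of the momenta of two distant cells is a product of neighbor exchanges along a path, each used at most twice. Thus, for any path from $x$ to $y$,
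\begin{equation}\label{path}
\fh(\vartheta_{xy})\les\sum_{e\in\text{path}}\sqrt{I_e}.
\end{equation}

By \eqref{odd} and \eqref{hloc}, $\|\mu_n^\tau-\mu_{n+1}^\tau\|_{\rm TV}\les\sqrt{I(n)}$ for $1\le n<N$. The Gaussian Poincar\'e inequality gives the same bound for $n=0$ and $n=N$, with $I_L$ and $I_R$ in place of $I(n)$. So \eqref{prod} implies
\begin{equation}\label{tv}
\|\mu_n^\tau-\mu_{n'}^\tau\|_{\rm TV}^2\les|n-n'|\Big(\frac1{T_R}-\frac1{T_L}\Big)J(\tau)+o(1).
\end{equation}
The distance between the two Maxwellians is at least a constant times $(T_L-T_R)/T_L$. Taking $n=0$ and $n'=N+1$ proves the lower bound in \eqref{mainineq}, in every dimension. Part (ii) of Theorem \ref{main} follows from \eqref{tv} and the upper bound, to which we now turn.

\subsection{Choice of scales and local moments}

Set
\begin{equation}\label{sigma}
\si=\frac{J^+}{N}\Big(\frac1{T_R}-\frac1{T_L}\Big).
\end{equation}
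The lower bound and the trivial inequality $J^+\le\gamma mT_L$ give
\[
(1-T_R/T_L)^2N^{-2}\les\si\les(T_L/T_R)N^{-1}.
\]
In particular, $\si$ is as small as we wish when $N\ge N_0$. Let $K$ be the largest power of two not exceeding
\[
\si^{-1/5}\ \text{ if }d\ge3,\qquad\si^{-1/4}\ \text{ if }d=2,\qquad\si^{-1/3}\ \text{ if }d=1 .
\]
For $N\ge N_0$ we have $K\le N/100$, and $K\le M$ if $d\ge2$. Put
\[
\delta=K\sqrt\si\le\si^{1/6},\qquad\si_n=\si+\sum_{|n'-n|\le3}I(n').
\]
By \eqref{prod}, there is a slab of layers $\cW=[n_0-2K,n_0+3K]\subset[10,N-10]$ such that
\begin{equation}\label{window}
\sum_{n\in\cW}\si_n\les K\si .
\end{equation}
In particular, $\si_n\les\delta^2$ for $n\in\cW$.

We shall truncate at the level $\theta=\si^{-\alpha}$. In exponents, such as $\theta^C$, the letter $C$ stands for a number that may change from line to line but does not depend on $\alpha$ or $\ell$. Only finitely many such numbers occur. We fix $\alpha>0$ so small that $\theta^C\le\si^{-1/20}$ for all of them. We then take $\ell_0$ large, depending on $\alpha$.

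For an edge $e=\{x,y\}$, let $\mathbf F_e\in\bbR^{2m}$ be the vector of forces, and
\[
X_e=\frac{R_e^2}{\min(s_x,s_y)^2},\qquad\Phi_e=\frac{|\tilde{\mathbf F}_e|}{R_e},\qquad U_e=(1+\Phi_e)\sqrt{X_e}.
\]

\begin{lm}\label{local}
Let $n\in\cW$, and let $e$ meet one of the layers $n,n+1,n+2$. Then
\begin{gather}
\E U_e^2\les1,\qquad\E\min(U_e,\theta^C)^C\les1,\label{loc1}\\
\E[X_e;X_e>\theta]\les\si_n,\qquad\E[U_e^2;U_e^2>\theta]\les\theta\si_n .\label{loc2}
\end{gather}
\end{lm}
{\bf Proof.} We drop the subscript $e$ from $R,X,\Phi,U$.

\emph{Step 1: the ratio $X$.} Let $\mu$ be the uniform probability measure on a sphere of $e$. Multiplying \eqref{logs} by $f^2$ and integrating by parts gives the Hardy inequality
\[
\int Xf^2d\mu\les\int\big(f^2+\Gamma_e(f)\big)d\mu .
\]
Apply it, on each sphere, to $\sqrt\nu$ minus its mean, and use the Poincar\'e inequality. For any function $0\le\psi\le1$ we obtain
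\begin{equation}\label{hardy}
\E[X\psi(X)]\les\int X\psi(X)\,d\mu+I_e .
\end{equation}
Under $\mu$, the ratio $s_x^2/R^2$ has the Beta$(\frac{m-1}2,\frac m2)$ law. So $X$ has finite $\mu$-moments of all orders below $(m-1)/2$. For $m$ large in terms of $\alpha$, it follows that
\begin{equation}\label{Xb}
\E X\les1,\qquad\E[X;X>\sqrt\theta]\les\si_n,\qquad\E[X^C;X\le\theta]\les1 .
\end{equation}

\emph{Step 2: moments of $\Phi$.} Write $p=\tilde\bp_e$ and $F=\tilde{\mathbf F}_e$. Let $\cR^2=\sum R_{e'}^2$, summed over the edges $e'$ that share a cell with $e$, including $e$ itself. Then $\cA p=F$, and $|\cA F|\les\cR$ because $V''$ is bounded. Consider
\[
\cD=|F||p|+F\cdot p+|p|^2,\qquad\Xi=(\Phi+2)\cR^2/\cD .
\]
We have $R^2\le\cD\le(2\Phi+1)R^2$, and direct differentiation gives
\[
|\nabla_p\cD|^2\le4(\Phi+2)\cD,\qquad F\cdot\nabla_p\cD\ge\Phi\cD-3\Phi R^2,\qquad|\nabla_F\cD|\le2R .
\]
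The function $\cD$ is convex in the momenta. Suppose that $x\in e\cap e'$. The vectors supported in $x$ and orthogonal to $\one$ and $\bp_x$ form a space of dimension $m-2$. It lies in the range of $\Pi_{e'}$, and the Hessian of $\cD$ equals $\Phi+2$ on it. Hence \eqref{lap} yields
\[
\frac{\cS\cD}{\cD}\ge(m-2)\Xi-O(\sqrt\Xi),\qquad\sum_{e'}\Gamma_{e'}(\log\cD)\le4\Xi .
\]
Moreover,
\[
\frac{\cA\cD}{\cD}\ge\Phi-3\Xi-O(\sqrt\Xi),\qquad\big|\cA\log|F|\big|\les\frac{\sqrt\Xi}{\Phi}.
\]
Let $f=|F|^{2a}\cD^{-a}$, with $a\ge2$ and $m\ge4a+10$. Combining these bounds, we get
\[
\frac{Lf}{f}\le-a\Phi-a(m-4a-9)\Xi+O\big((1+\Phi^{-1})\sqrt\Xi\big)\le-a\Phi+O(1+\Phi^{-2}).
\]
Since $(\Phi^2/(2\Phi+1))^a\le f\le\Phi^{2a}$, this means that $\Phi^{a+1}\les-Lf+O(1)$. As $f\ge0$, we conclude that
\begin{equation}\label{Phib}
\E\Phi^{a+1}\les1 .
\end{equation}

\emph{Step 3: joint moments.} Fix $y\in e$, and let
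\[
\psi=\log(R/s_y)\ge0,\qquad Y=\cR^2/R^2\ge1,\qquad Y'=\sum_{e'\ni y}R_{e'}^2/s_y^2 .
\]
Repeat the computation of Step 2 with $R^2$ in place of $\cD$, and use $|\cA\Phi|\les\Phi^2+\sqrt Y$. This gives
\[
L\Phi^a\le-\tfrac12\Phi^aY+O(1+\Phi^{a+1}).
\]
By \eqref{logs},
\[
L\psi\le-(m-3)Y'+O(Y+\Phi\sqrt{Y'}),\qquad\sum_{e'}|\Gamma_{e'}(\Phi^a,\psi)|\les\Phi^a(Y+\sqrt{YY'}).
\]
For a large enough constant $c$, Young's inequality now yields
\[
L\big(\Phi^a(c+\psi)\big)\le-\Phi^aY'+O\big((1+\psi)(1+\Phi^{a+2})\big).
\]
We have $\psi^2\les X$. So \eqref{Xb}, and \eqref{Phib} with a larger exponent, show that $\E[\Phi^aX]\les1$, provided that $m$ is large in terms of $a$.

This gives $\E U^2\les1$. If $U^2>\theta$, then $(1+\Phi)^2>\sqrt\theta$ or $X>\sqrt\theta$. The first event contributes $O(\si)$ to $\E U^2$ when $a$ is large in terms of $\alpha$. The rest contributes $O(\sqrt\theta\si_n)$, by \eqref{Xb}. This proves \eqref{loc2}. The remaining bound in \eqref{loc1} follows from \eqref{Xb} and \eqref{Phib}, since $\theta^C\si_n\les1$. \qed

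\medskip
Splitting according to whether $X_e\le\theta$, we obtain from the lemma that
\begin{equation}\label{fX}
\|f\sqrt{X_e}\|_2\les1\qquad\text{if }|f|\les\theta^C\text{ and }\|f\|_4\les1 .
\end{equation}

\subsection{The upper bound}

We attach to every cell $y$ two auxiliary variables $g'_y$ and $g''_y$. They are all independent of each other and of $(t,\om)$, with densities proportional to $(1+g^2)^{-20}$ and $(\cosh g)^{-40}$, respectively. Expectations now include these variables. With $b=\si^{-1/2}$, let
\begin{equation}\label{hat}
\hat s_y=s_ye^{g''_y},\qquad\hat u_y=u_y+b\,\hat s_y\,g'_y .
\end{equation}
Let $\cG_n$ be the $\si$-algebra generated by $t$, the configuration $\om_{\le n}$ in layers $1,\dots,n$, and the variables $\zeta=(\hat u_y,\hat s_y)_{y\in\text{layer }n+1}$. Thus we see the hot side exactly and the next layer very roughly. The rough observation will serve to control the noise that acts across the cut.

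Let $j(x)$ be the corner of the cell $x$ with the smallest coordinates. If $x$ is in layer $n$, then $F_{j(x)}$ depends only on the positions in layers up to $n$. Fix a smooth function $0\le\chi\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $x$ in layer $n$, define the following vectors in $\bbR^m$:
\[
D_x=(F_i-F_{j(x)})_{i\in x},\qquad D'_x=\chi\Big(\frac{|D_x|}{\theta s_x}\Big)D_x,\qquad\xi_x=D'_x-\E[D'_x|\cG_n].
\]
The last one is the unpredictable part of the force. Since $|D_x|\les s_xU_e$ for $e\ni x$, we have
\begin{equation}\label{xi}
|\xi_x|\le4\theta s_x,\qquad\|\xi_x/s_x\|_C\les1 .
\end{equation}
Finally, with $y=x+\bfe_1$, $z=x+2\bfe_1$, $e=\{x,y\}$ and $e'=\{y,z\}$, let
\[
\chi_x=\chi(X_e/\theta)\chi(X_{e'}/\theta),\qquad h_x=(m-3)\chi_x\frac{\bp_x-u_z\one}{s_z^2}.
\]
The number $\mathcal J_n=\E[\xi_x\cdot h_x]$ depends only on the layer $n$ of $x$. It is the main part of the entropy flux.

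\begin{prop}\label{P1}
For $n\in\cW$,
\[
J(\tau)/T_L\le\mathcal J_n+O(\si_n/\sqrt\si)+o(1).
\]
\end{prop}

\begin{prop}\label{P2}
With $r$ running over the powers of two,
\[
\Big|\frac1K\sum_{n=n_0+1}^{n_0+K}\mathcal J_n\Big|\les\sqrt\si\sum_{1\le r\le K}r^{1-d/2}+\theta^C\Big[\delta^2+\sqrt{\si\delta K}+(K^{-d/2}+\si^{1/4})(K^{-d/2}+\delta)\Big].
\]
\end{prop}

Let us finish the proofs of the theorems. Average Proposition \ref{P1} over $n_0<n\le n_0+K$, use \eqref{window}, and let $\tau\to\infty$. This bounds $J^+/T_L$ by a constant times the right side of Proposition \ref{P2}.

For $d\ge3$ the sum over $r$ is bounded, and the square bracket is $O(\si^{11/20})$. So $J^+/T_L\les\sqrt\si$. Inserting \eqref{sigma}, we get
\[
J^+\les\frac{T_L^2}{N}\Big(\frac1{T_R}-\frac1{T_L}\Big)=\frac{T_L}{T_R}\,\frac{T_L-T_R}{N},
\]
which completes the proof of Theorem \ref{main}.

For $d=2$ we obtain $J^+/T_L\les\si^{1/2-C\alpha}$, and for $d=1$ we obtain $J^+/T_L\les\si^{1/3-C\alpha}$. Inserting \eqref{sigma} and taking $\alpha$ small in terms of $\eta$ gives Theorem \ref{low}. \qed

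\section{The entropy flux: proof of Proposition \ref{P1}}\label{flux}

Throughout this section $x$ is a cell of layer $n$, and $y,z,e,e'$ are as above. We call a quantity \emph{negligible} if it is $O(\si_n/\sqrt\si)$. Since $\si_n\ge\si$, each of $\sqrt{\si_n}$, $b^{-1}$, $b\si_n$ and $\theta^C\si_n$ is negligible. We write $\nabla_x$ for $\nabla_{\bp_x}$, and $w=(1+|g_y'|)e^{|g_y''|}$. The variable $w$ is independent of $(t,\om)$, and $\E w^{20}<\infty$.

\subsection{Entropy balance of the hot side}

Let $\sk(\zeta|\om)$ be the conditional density of $\zeta$, and let $\rho=\rho_t$ be the joint density of $(\om_{\le n},\zeta)$. Our choice of the laws of $g'$ and $g''$ gives
\begin{equation}\label{kb}
b\hat s_y\big(|\partial_{u_y}\log\sk|+|\partial_{\hat u_y}\log\sk|\big)+|s_y\partial_{s_y}\log\sk|+|\hat s_y\partial_{\hat s_y}\log\sk|\les1 .
\end{equation}
The derivatives of $\log\rho$ in $\om_{\le n}$ are the conditional expectations, given $\cG_n$, of those of $\log\nu$. Its derivatives in $\zeta$ are the conditional expectations of those of $\log\sk$.

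Let $\varphi(t,\om)$ be the average of $\log\rho$ over the auxiliary variables. It depends on $\bp_y$ only through $(u_y,s_y)$. By \eqref{hat} and \eqref{kb},
\begin{equation}\label{phib}
|\partial_{u_y}\varphi|\les\frac1{bs_y},\qquad|s_y\partial_{s_y}\varphi|\les1 .
\end{equation}
We have $\frac d{dt}\Ent(\rho_t)=-\int\varphi\,\partial_t\nu_t$. The cold bath does not contribute to this derivative. After averaging in time, the hot bath contributes
\[
\gamma\sum_{i\in\text{layer }1}\big(T_L\E(\partial_{p_i}\log\rho)^2-1\big)\ge\gamma\sum_{i\in\text{layer }1}\big(1-\E p_i^2/T_L\big)=M^{d-1}\frac{J(\tau)}{T_L}.
\]
As before, $\Ent(\rho_\tau)$ is bounded above by a multiple of $\log\tau$. Therefore
\begin{equation}\label{bal}
M^{d-1}\frac{J(\tau)}{T_L}\le\E\cA\varphi-\sum_{\bar e}\E\,\Gamma_{\bar e}(\log\nu,\varphi)+o(1),
\end{equation}
where the sum is over all edges.

An edge inside the first $n$ layers has $\E\Gamma_{\bar e}(\log\nu,\varphi)=\E\Gamma_{\bar e}(\log\rho)\ge0$, and can be dropped. For an edge $\bar e\ni y$, the terms with a derivative of $\varphi$ in $\bp_y$ are $O(\sqrt{I_{\bar e}\E X_{\bar e}})$ by \eqref{phib}, hence negligible. For each $x$, what remains of the sum is
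\[
\E[v_*\cdot Z],\qquad Z=\nabla_x\log\rho=\E[\nabla_x\log\nu|\cG_n],
\]
where $(v_*,v_*')=R_e^2\Pi_e\nabla_{\bp_e}\log\nu\in\bbR^m\times\bbR^m$.

Next we simplify $\E\cA\varphi$. Consider the vector field in the variables $(\om_{\le n},\zeta)$ with $\dot q_i=p_i$ in the first $n$ layers and $\dot p_i=F_i$ in the first $n-1$ layers, and with
\[
\dot\bp_x=F_{j(x)}\one,\qquad\dot{\hat u}_y=F_{j(x)},\qquad\dot{\hat s}_y=0 .
\]
It is divergence free, so the derivative of $\log\rho$ along it has mean zero. Subtracting this derivative, we get
\[
\E\cA\varphi=\sum_x\E\Big[D_x\cdot Z+(\cA u_y-F_{j(x)})\partial_{u_y}\varphi+(\cA\log s_y)\,s_y\partial_{s_y}\varphi\Big].
\]
The second term is $O(b^{-1}\E U_e)$. The third is odd under the reflection of $\tilde\bp_y$, and is $O(U_e)$. So it is negligible by \eqref{odd} and \eqref{hloc}. Thus, up to negligible terms,
\begin{equation}\label{bal2}
J(\tau)/T_L\le\E[D_x\cdot Z]-\E[v_*\cdot Z]+o(1).
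\end{equation}

\subsection{Decomposition of $Z$}

For $v\in\bbR^m$, define a vector field on the momenta of $y$ by
\[
v^y=\frac{v\cdot\one}{m}\,\one+\frac{c_y(v)}{s_y^2}\,\tilde\bp_y,\qquad c_y(v)=v\cdot(\bp_x-u_y\one),
\]
and define $v^z$ in the same way. Then
\begin{equation}\label{div}
v^y\cdot\one=v\cdot\one,\qquad v^y\cdot\bp_y=v\cdot\bp_x,\qquad\nabla_y\cdot v^y=(m-3)\frac{c_y(v)}{s_y^2}.
\end{equation}
So $(v,-v^y)$ is tangent to the spheres of $e$, and $(v^y,-v^z)$ is tangent to those of $e'$. Integrating by parts in $\bp_y$ at fixed $\zeta$, we obtain
\begin{equation}\label{Z}
v\cdot Z=\E\Big[(v\cdot\nabla_x-v^y\cdot\nabla_y)\log\nu-(m-3+s_y\partial_{s_y}\log\sk)\frac{c_y(v)}{s_y^2}-\frac{v\cdot\one}{m}\partial_{u_y}\log\sk\,\Big|\,\cG_n\Big].
\end{equation}
Introduce the random norm
\[
[v]=R_e^{-1}\big(|v|+|c_y(v)|/s_y\big).
\]
Since $|c_y(v)|\les|v|R_e$, we have $[v]\les|v|/s_y$.

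Let $Z^0$ be the contribution of the middle term of \eqref{Z} on the event $X_e\le\theta$. Then
\begin{equation}\label{Z0}
|Z^0|\les\bar X/s_x,\qquad\bar X=\E[X_e1_{X_e\le\theta}|\cG_n],\qquad\bar X\le\theta,\quad\|\bar X\|_4\les1 .
\end{equation}
The rest is $Z^1=\E[\mathfrak z|\cG_n]$ for a random vector $\mathfrak z$. By \eqref{gamma} and \eqref{kb}, for all $v$,
\begin{equation}\label{Z1}
|v\cdot\mathfrak z|\les w\,\beta\,[v],\qquad\beta=\sqrt{\Gamma_e(\log\nu)}+\sqrt{X_e}\,(1_{X_e>\theta}+b^{-1}).
\end{equation}
Lemma \ref{local} gives $\|\beta\|_2^2\les\si_n$.

\subsection{The noise across the cut}

The vector $(v_*,v_*')$ is tangent to a sphere of $e$ and has length $R_e\sqrt{\Gamma_e(\log\nu)}$. Tangency gives $c_y(v_*)=-v_*'\cdot\tilde\bp_y$. Hence $[v_*]\les\beta$ and $|v_*|/s_x\le\beta\sqrt{X_e}$. By \eqref{Z0} and \eqref{fX}, $\E[v_*\cdot Z^0]$ is negligible.

To handle $Z^1$, we compare $[v]$ with the $\cG_n$-measurable norm
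\[
[v]_*=\frac1{\hat R}\Big(|v|+\frac{|v\cdot(\bp_x-\hat u_y\one)|}{b\hat s_y}\Big),\qquad\hat R=s_x+b\hat s_y+|u_x-\hat u_y| .
\]
We claim that
\begin{equation}\label{norms}
[v]_*\les w^2[v],\qquad[v]\les b\,w^2[v]_* .
\end{equation}
Indeed, \eqref{hat} gives
\[
\hat R[v]_*\les wR_e[v],\qquad R_e[v]\les bw\hat R[v]_*,\qquad R_e\les w\hat R,\qquad\hat R\les R_e+wbs_y .
\]
These imply the first inequality in \eqref{norms}, and the second one when $bs_y\le R_e$. If $bs_y>R_e$, then $[v]\les|v|/s_y\les wb|v|/\hat R$, so the second one holds in this case too.

By \eqref{Z1} and \eqref{norms}, $|v\cdot Z^1|\les b[v]_*\E[w^3\beta|\cG_n]$ simultaneously for all $v$. Therefore
\[
|\E[v_*\cdot Z^1]|\les b\,\|w^2\beta\|_2\|w^3\beta\|_2\les b\si_n .
\]
So the last expectation in \eqref{bal2} is negligible.

\subsection{The force across the cut}

The vector $D_x-D_x'$ vanishes unless $U_e^2>\theta$. By \eqref{Z0} and \eqref{loc2}, its pairing with $Z^0$ has expectation $O(\theta^C\si_n)$. We also have $|Z^1|\les\hat s_y^{-1}\E[w^2\beta|\cG_n]$ and $|D_x|/\hat s_y\les wU_e$. So its pairing with $Z^1$ has expectation $O(\sqrt{\si_n})$. We may thus replace $D_x$ by $D_x'$ in \eqref{bal2}.

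By the definitions of $Z$ and $\xi=\xi_x$,
\[
\E[D_x'\cdot Z]=\E[D_x'\cdot\nabla_x\log\nu]-\E[\xi\cdot\nabla_x\log\nu].
\]
The first term equals $-\E[\nabla_x\cdot D'_x]$. The forces do not depend on the momenta, so only the cutoff is differentiated, and this term is $O(\theta^C\si_n)$. In the second term we split the vector field as follows:
\[
\xi\cdot\nabla_x=(\xi\cdot\nabla_x-\xi^y\cdot\nabla_y)+\chi_x(\xi^y\cdot\nabla_y-\xi^z\cdot\nabla_z)+(1-\chi_x)\xi^y\cdot\nabla_y+\chi_x\xi^z\cdot\nabla_z .
\]
The first two fields are tangent to the spheres of $e$ and $e'$. Applied to $\log\nu$, they are bounded by constants times
\[
\frac{|\xi|}{s_x}\sqrt{X_e\Gamma_e(\log\nu)}\qquad\text{and}\qquad\chi_x\frac{|\xi|}{s_x}(X_eX_{e'})^C\sqrt{\Gamma_{e'}(\log\nu)} .
\]
Both have expectation $O(\sqrt{\si_n})$, by \eqref{xi}, \eqref{fX} and \eqref{loc1}.

For the third field, integrate by parts in $\bp_y$ at fixed $\zeta$. The density is then $\nu\sk$, and $\xi$ does not depend on $\bp_y$. Let $\Omega=\{\max(X_e,X_{e'})>\theta\}$. By \eqref{kb}, \eqref{div} and \eqref{loc2}, the result is bounded by a constant times
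\[
\E\big[w|\xi^y|/s_y;\Omega\big]\les\theta\,\E[X_e;\Omega]\les\theta^C\si_n .
\]
For the fourth field, integrate by parts in $\bp_z$. The derivative of $\chi_x$ contributes $O(\theta^C\si_n)$, and by \eqref{div} the rest is $-\E[\xi\cdot h_x]$.

Thus $\E[D_x\cdot Z]=\mathcal J_n$ up to negligible terms, and the proposition follows from \eqref{bal2}. \qed

\section{The multiscale estimate: proof of Proposition \ref{P2}}\label{multi}

\subsection{A reference cell}

We work in the box of cells $\cW\times[1,K]^{d-1}$. It contains the cube $Q=(n_0,n_0+K]\times[1,K]^{d-1}$. Any two cells of the box can be joined by a path whose transversal part lies in a layer with $\si_n\les\si$. So \eqref{path} and \eqref{window} give
\begin{equation}\label{far}
\fh(\vartheta_{xy})\les\delta .
\end{equation}

Fix a cell $o$ of the box in layer $n_0-2K$. We shall measure the momenta in the frame and in the units of this cell. For $x\ne o$, let $\Lambda_x$ be given by the formula for $X_e$, applied to the pair $\{x,o\}$. Exchange $x$ with a neighbor of $o$, and use \eqref{move}, \eqref{far} and Lemma \ref{local}. This yields
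\begin{equation}\label{Lam}
\bbP(\Lambda_x>\theta)\les\delta^2,\qquad\E\min(\Lambda_x,\theta^C)^C\les1 .
\end{equation}
Define two vectors in $\bbR^2$:
\[
W_x=1_{\Lambda_x\le\theta}\Big(\frac{\xi_x\cdot(\bp_x-u_o\one)}{s_o^2},\frac{\xi_x\cdot\one}{s_o}\Big),\qquad
\lambda_x=1_{\Lambda_x\le\theta}\,(m-3)\frac{s_o^2}{s_x^2}\Big(1,\frac{u_o-u_x}{s_o}\Big).
\]
They are $O(\theta^C)$, and $\|\lambda_x\|_C\les1$. The variable $\xi_x\cdot h_x$ is also $O(\theta^C)$, and it equals $W_x\cdot\lambda_{x+2\bfe_1}$ outside an event of probability $O(\delta^2)$. Hence
\begin{equation}\label{T1}
\frac1K\sum_{n=n_0+1}^{n_0+K}\mathcal J_n=\frac1{|Q|}\sum_{x\in Q}\E[W_x\cdot\lambda_{x+2\bfe_1}]+O(\theta^C\delta^2).
\end{equation}

\subsection{Cancellations within a layer}

The martingale property produces cancellations between different layers. Those within a layer come from the next two lemmas. Write
\[
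\cE(k)=\sqrt k+\theta^C\sqrt\delta\,k .
\]

\begin{lm}\label{sum}
Let $f_1,\dots,f_k$ satisfy $|f_a|\les\theta^C$ and $\|f_a\|_4\les1$. Suppose that for each $a$ there is an orthogonal involution $\vartheta_a$, with $\fh(\vartheta_a)\les\delta$, under which $f_a$ is odd and the other functions are invariant. Then $G=\sum_af_a$ satisfies
\[
\|G\|_2\les\sqrt k+\theta^C\delta k,\qquad\|G\|_4\les\cE(k).
\]
\end{lm}
{\bf Proof.} Let $G_a=G-f_a$. The function $f_aG_a^3$ is odd under $\vartheta_a$, and it is $O(\theta^CkG_a^2)$. By \eqref{odd},
\[
\E G^4=\sum_a\E[f_a(G^3-G_a^3)]+\sum_a\E[f_aG_a^3]\les(k+\theta^C\delta k^2)(\|G\|_4^2+1).
\]
In the same way, $\E G^2\les k+\theta^C\delta k(\|G\|_2+1)$. \qed

\begin{lm}\label{layer}
If $S\subset Q$ consists of $k$ cells of one layer, then $\|\sum_{x\in S}W_x\|_3\les\cE(k)$.
\end{lm}
{\bf Proof.} Let $n$ be the layer. The coefficients of $\xi_x$ in $W_x$ are $\cG_n$-measurable, so by Jensen's inequality we may replace $\xi_x$ by $D_x'$. We treat each of the $m$ coordinates separately. Thus let $i=i(x)\ne j(x)$ be the site at a fixed position in the cell $x$.

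Put $U_x=\sum_{e\ni x}U_e$. Call $x$ \emph{good} if $\Lambda_x\le\theta$ and $U_e^2\le\theta$ for all $e\ni x$. This fails with probability $O(\delta^2)$. So we may change each summand by $O(\theta^C)$ when $x$ is not good, at a total cost $O(\theta^C\sqrt\delta k)$ in $L^4$.

\emph{Step 1: the second component of $W_x$.} Let
\[
d_x=\chi\Big(\frac{s_x}{\theta s_o}\Big)\frac{D'_{x,i}}{s_o},\qquad a_x=\chi\Big(\frac{s_x}{\theta s_o}\Big)\frac{p_i-p_{j(x)}}{s_o},\qquad G=\sum_{x\in S}d_x,\qquad P=\sum_{x\in S}a_x .
\]
It suffices to prove that $\|G\|_4\les\cE(k)$. We use the fact that $G$ is essentially the time derivative of $P$.

The function $\cA D_{x,i}/s_o$ is a sum of $4d$ terms of the form $V''(\cdot)(p_l-p_{l'})/s_o$, where $l,l'$ are neighboring sites. Let $d_x'$ be this sum with each term set to zero when $|p_l-p_{l'}|>\theta^2s_o$, and put $G'=\sum_{x\in S}d'_x$. Each term is odd under the exchange of $p_l$ and $p_{l'}$. For terms of a given type, the pairs $\{l,l'\}$ of different cells are disjoint. Similarly, $a_x$ is odd under the exchange of $p_i$ and $p_{j(x)}$. The moment conditions of Lemma \ref{sum} follow from \eqref{loc1} and \eqref{Lam}, so
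\begin{equation}\label{PG}
\|P\|_4+\|G'\|_4\les\cE(k).
\end{equation}

Let $\phi=\cA\log s_o$, so that $|\phi|\le U_o$. Then
\[
\cA a_x=d_x-\phi a_x+\varepsilon_x,\qquad\cA d_x=d_x'-\phi d_x+\varepsilon_x' .
\]
The remainders vanish when $x$ is good, and they are always $O(\theta^C(U_x+U_o))$. By \eqref{loc2}, their $L^2$ norms are $O(\theta^C\delta)$. The function $G^3P$ is bounded, so $\E L(G^3P)=o(1)$. Written out, this says that
\begin{equation}\label{vir}
\begin{split}
\E G^4={}&-3\E[G^2PG']-\sum_x\E[G^3\varepsilon_x+3G^2P\varepsilon_x']+4\sum_x\E[G^3\phi a_x]\\
&+\sum_e\E\,\Gamma_e(\log\nu,G^3P)+o(1).
\end{split}
\end{equation}
We shall use the bound $|G|+|P|\les\theta^Ck$. Together with \eqref{loc2}, it gives
\begin{equation}\label{GU}
\|G^2U_x\|_2\les\theta^C(\|G\|_4^2+k^2\delta),\qquad x\in S\cup\{o\}.
\end{equation}

The first term on the right of \eqref{vir} is $O(\cE(k)^2\|G\|_4^2)$, by \eqref{PG}. The second is $O(\theta^Ck^2\delta\|G\|_4^2)$. In the third, the exchange of $p_i$ and $p_{j(x)}$ leaves $G$ and $\phi$ unchanged, so $G^3\phi a_x$ is odd and \eqref{odd} applies. In the fourth, $I_e\les\delta^2$. Moreover, $\sqrt{\Gamma_e(G^3P)}$ is $O(\theta^CkG^2U_e)$ for the $O(k)$ edges meeting $S$, is $O(\theta^Ck^2G^2U_e)$ for the edges containing $o$, and vanishes for all other edges. By \eqref{GU}, the third and fourth terms are both
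\[
O\big(\theta^Ck^2\delta(\|G\|_4^2+k^2\delta)\big).
\]
Altogether, $\|G\|_4^4\les\cE(k)^2\|G\|_4^2+\cE(k)^4$, and so $\|G\|_4\les\cE(k)$.

\emph{Step 2: the first component of $W_x$.} Let
\[
\bar d_x=\frac{D_{x,i}}{s_o}1_{|D_{x,i}|\le\theta^2s_o},\qquad\psi_x=\frac{p_{i(x)}-u_o}{s_o}1_{\Lambda_x\le\theta}.
\]
We have to bound $\sum_{x\in S}\bar d_x\psi_x$. Since $\bar d_x=d_x$ when $x$ is good, Step 1 gives $\|\sum_x\bar d_x\|_4\les\cE(k)$. Let $\bar\psi$ be the mean of $\psi$ over $S+\bfe_1$. Averaging over all bijections $\pi:S\to S+\bfe_1$, we can write
\[
\sum_{x\in S}\bar d_x\psi_x=\mathop{\rm Av}_\pi\sum_{x\in S}\bar d_x(\psi_x-\psi_{\pi x})+\bar\psi\sum_{x\in S}\bar d_x .
\]
The variables $\bar d_x$ depend only on $q$ and $s_o$. So Lemma \ref{sum} applies to each inner sum, with the exchanges $\vartheta_{x,\pi x}$. The last term is $O(\cE(k))$ in $L^3$, by H\"older's inequality and the bound $\|\bar\psi\|_{12}\les1$. \qed

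\subsection{Summation over scales}

For a cube of cells $B$, denote by $W_B$ and $\lambda_B$ the averages of $W_x$ and $\lambda_x$ over $B$. Let $\cH_n$ be generated by $t$ and by all the variables $q,p,g',g''$ of the first $n$ layers. If $x$ is in layer $n$, then $W_x$ is $\cH_{n+1}$-measurable and $\E[W_x|\cH_n]=0$. Burkholder's inequality gives $\|\sum f_n\|_3^2\les\sum\|f_n\|_3^2$ for martingale differences $f_n$. So, by Lemma \ref{layer}, a cube $B\subset Q$ of side $r$ satisfies
\begin{equation}\label{WB}
\|W_B\|_3\les r^{-d}\sqrt r\,\cE(r^{d-1})=r^{-d/2}+\theta^C\sqrt{\delta/r}.
\end{equation}

For a dyadic subcube $B\subset Q$ of side $r$, let $B^+=B+2r\bfe_1$. Set
\[
\mathcal T_r=\mathop{\rm Av}_{B\text{ of side }r}\E[W_B\cdot\lambda_{B^+}].
\]
The main term in \eqref{T1} is $\mathcal T_1$. If $\hat B$ denotes the dyadic parent of $B$, then
\[
\mathcal T_r-\mathcal T_{2r}=\mathop{\rm Av}_{B}\ \mathop{\rm Av}_{y\in B^+,\,y'\in\hat B^+}\E[W_B\cdot(\lambda_y-\lambda_{y'})].
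\]
Both $y$ and $y'$ lie at least two layers beyond $B$, so $W_B$ does not depend on their momenta. The integrand is therefore odd under $\vartheta_{yy'}$. By \eqref{odd} and the bound $\|\lambda_y\|_6\les1$, its expectation is $O(\fh(\vartheta_{yy'})\|W_B\|_3)$. If $y$ is in layer $n$, then \eqref{path} gives
\[
\fh(\vartheta_{yy'})\les r\sqrt{\si_n}+\sum_{n'\in\cW,\ |n'-n|\le6r}\sqrt{\si_{n'}} .
\]
As $B$ and $y$ vary, $n$ is uniformly distributed over $K$ layers of $\cW$. By \eqref{window}, the average of the right side is $O(r\sqrt\si)$. Using \eqref{WB} and summing over $r<K$, we obtain
\begin{equation}\label{tele}
|\mathcal T_1-\mathcal T_K|\les\sqrt\si\sum_rr^{1-d/2}+\theta^C\sqrt{\si\delta K}.
\end{equation}

It remains to estimate $\mathcal T_K$. Let $Q^-=Q-K\bfe_1$. Since $\lambda_{Q^-}$ is $\cH_{n_0}$-measurable, we have $\E[W_Q\cdot\lambda_{Q^-}]=0$. The difference $\lambda_{Q^+}-\lambda_{Q^-}$ is the average of $\lambda_y-\lambda_{y-3K\bfe_1}$ over $y\in Q^+$. By \eqref{far}, Lemma \ref{sum} applies to each of its two components. Together with \eqref{WB} and the identity $\delta/K=\sqrt\si$, this gives
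\begin{equation}\label{end}
|\mathcal T_K|\le\|W_Q\|_2\|\lambda_{Q^+}-\lambda_{Q^-}\|_2\les\theta^C(K^{-d/2}+\si^{1/4})(K^{-d/2}+\delta).
\end{equation}
The proposition follows from \eqref{T1}, \eqref{tele} and \eqref{end}. \qed

\appendix

\section{Proof of Proposition \ref{reg}}\label{appA}

\emph{Part (i).} By (V), the Stratonovich equation associated with \eqref{gen} has coefficients whose derivatives of all positive orders are bounded. It generates a flow of diffeomorphisms $\Psi_t$, see \cite[Chapter 4]{Kun}. On bounded time intervals, the derivatives of $\Psi_t^{\pm1}(\om)$ and the inverse of $\nabla\Psi_t(\om)$ have moments of all orders, uniformly in $\om$. So does the ratio $(1+|\om|)/(1+|\Psi_t^{-1}(\om)|)$.

All the vector fields are divergence free, except for the friction, whose divergence is constant. Hence $\nu_t$ is the mean of the random densities $e^{ct}\nu_0\circ\Psi_t^{-1}$, for some constant $c$. It follows that $\nu_t$ is a Schwartz function. The functional $\int|\nabla\log\nu|^a\nu$ is convex. So its value at $\nu_t$ is at most the mean of $\int|(\nabla\Psi_t)^{-1}|^a|\nabla\log\nu_0|^a\nu_0$, which is finite.

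This also justifies the computations made in the text. The test functions of Lemmas \ref{local} and \ref{layer} have at most power singularities on the subspaces $\{s_x=0\}$, which have codimension $m-1$. For large $m$, they and the derivatives that we use are integrable against Schwartz functions.

To differentiate $\Ent(\rho_t)$, first replace $\log\rho$ by $\log(\rho+a)$, with $a>0$. The gradient of the corresponding $\varphi$ is bounded, uniformly in $a$, by a constant times the average over the auxiliary variables of
\[
\big|\E[\nabla\log\nu|\cG_n]\big|+\sum_ys_y^{-1}.
\]
This function is in $L^4$. We can therefore integrate by parts, and then let $a\to0$ by dominated convergence. The entropy $\Ent(\rho_t)$ is finite, because $\rho_t$ has finite second moments and is bounded by a multiple of $\prod_y\hat s_y^{-2}$. The same argument applies to $\Ent(\nu_t)$.

\medskip
\emph{Part (ii).} We use a high energy scaling argument, as in \cite{RT}. Subtracting an affine function from $V$ does not change the forces, so we assume that $V(0)=V'(0)=0$. For fixed $N$ and $M$, the energy $H$ is then comparable to $|\om|^2$.

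Let $\mathbf E_\om$ be the expectation for the process started at $\om$. We claim that there is $c>0$ such that
\begin{equation}\label{diss}
\mathbf E_\om\int_0^1\sum_{i\in\text{layer }1}p_i^2(t)\,dt\ge cH(\om)
\end{equation}
whenever $H(\om)$ is large. If not, there are initial points with energies $E_k\to\infty$ for which the left side is $o(E_k)$. Divide $(q,p)$ by $\sqrt{E_k}$. The temperatures become $T_L/E_k$ and $T_R/E_k$, and $V'$ becomes $V'(\sqrt{E_k}\,\cdot)/\sqrt{E_k}$. Along a subsequence, these functions converge locally uniformly to an increasing bi-Lipschitz function, and the initial points converge to a nonzero point. By Gronwall's inequality, the processes converge in $L^2$ to a solution of the limiting equation, with zero temperatures.

In the limit, $p$ vanishes in layer $1$ on $[0,1]$. For $i$ in a cell $x$ of that layer, the quadratic variation of $p_i$ is then zero. So $\Gamma_e(p_i)=0$ for $e=\{x,x+\bfe_1\}$, which forces $p$ to vanish in layer $2$. By induction, $p\equiv0$. Hence the forces vanish, and $q=0$ by strict convexity. This contradicts the fact that the initial point is nonzero, and proves \eqref{diss}.

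The energy balance and \eqref{diss} give $\mathbf E_\om H(\om(1))\le(1-c')H(\om)+c''$ for all $\om$, with $c'>0$. By the Krylov-Bogoliubov argument an invariant probability measure exists, and every invariant probability measure has finite mean energy.

Finally, we check H\"ormander's condition. The baths provide $\partial_{p_i}$ for $i$ in the first layer. The bracket of $\partial_{p_i}$ with the drift gives $\partial_{q_i}$. Since $V''>0$, a further bracket gives $\partial_{p_{i+\bfe_1}}$, modulo the fields already obtained. Proceeding plane by plane, we get all directions. Hence every invariant measure has a smooth density. \qed

\begin{thebibliography}{99}

\bibitem{BBO1} G. Basile, C. Bernardin, S. Olla, Momentum conserving model with anomalous thermal conductivity in low dimensional systems, Phys. Rev. Lett. 96 (2006), 204303.

\bibitem{BBO2} G. Basile, C. Bernardin, S. Olla, Thermal conductivity for a momentum conservative model, Comm. Math. Phys. 287 (2009), 67--98.

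\bibitem{BOS} G. Basile, S. Olla, H. Spohn, Energy transport in stochastically perturbed lattice dynamics, Arch. Ration. Mech. Anal. 195 (2010), 171--203.

\bibitem{BO1} C. Bernardin, S. Olla, Fourier's law for a microscopic model of heat conduction, J. Stat. Phys. 121 (2005), 271--289.

\bibitem{BO2} C. Bernardin, S. Olla, Transport properties of a chain of anharmonic oscillators with random flip of velocities, J. Stat. Phys. 145 (2011), 1224--1255.

\bibitem{BLLO} F. Bonetto, J. L. Lebowitz, J. Lukkarinen, S. Olla, Heat conduction and entropy production in anharmonic crystals with self-consistent stochastic reservoirs, J. Stat. Phys. 134 (2009), 1097--1119.

\bibitem{BLR} F. Bonetto, J. L. Lebowitz, L. Rey-Bellet, Fourier's law: a challenge to theorists, in Mathematical Physics 2000, Imperial College Press, 2000, 128--150.

\bibitem{Cha} S. Chatterjee, Stein's method for concentration inequalities, Probab. Theory Related Fields 138 (2007), 305--321.

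\bibitem{EPR} J.-P. Eckmann, C.-A. Pillet, L. Rey-Bellet, Entropy production in nonlinear, thermally driven Hamiltonian systems, J. Stat. Phys. 95 (1999), 305--331.

\bibitem{EMY} R. Esposito, R. Marra, H.-T. Yau, Diffusive limit of asymmetric simple exclusion, Rev. Math. Phys. 6 (1994), 1233--1267.

\bibitem{FFL} J. Fritz, T. Funaki, J. L. Lebowitz, Stationary states of random Hamiltonian systems, Probab. Theory Related Fields 99 (1994), 211--236.

\bibitem{GPV} M. Z. Guo, G. C. Papanicolaou, S. R. S. Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions, Comm. Math. Phys. 118 (1988), 31--59.

\bibitem{Hol} R. Holley, Free energy in a Markovian model of a lattice spin system, Comm. Math. Phys. 23 (1971), 87--99.

\bibitem{JKO} M. Jara, T. Komorowski, S. Olla, Superdiffusion of energy in a chain of harmonic oscillators with noise, Comm. Math. Phys. 339 (2015), 407--453.

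\bibitem{KO} T. Komorowski, S. Olla, Boundary thermalization in superdiffusive energy transport, arXiv:2607.13229 (2026).

\bibitem{KOR} T. Komorowski, S. Olla, L. Ryzhik, Asymptotics of the solutions of the stochastic lattice wave equation, Arch. Ration. Mech. Anal. 209 (2013), 455--494.

\bibitem{Kun} H. Kunita, Stochastic Flows and Stochastic Differential Equations, Cambridge University Press, 1990.

\bibitem{RT} L. Rey-Bellet, L. E. Thomas, Exponential convergence to non-equilibrium stationary states in classical statistical mechanics, Comm. Math. Phys. 225 (2002), 305--329.

\bibitem{SD} K. Saito, A. Dhar, Heat conduction in a three dimensional anharmonic crystal, Phys. Rev. Lett. 104 (2010), 040601.

\bibitem{SI} H. Shiba, N. Ito, Anomalous heat conduction in three-dimensional nonlinear lattices, J. Phys. Soc. Jpn. 77 (2008), 054006.

\end{thebibliography}

\end{document}
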